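# Existence of rotating boson, Dirac and Proca stars

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that rotating boson stars exist. For every azimuthal number $k\neq0$ and every frequency just below the mass of the field, the Einstein–Klein–Gordon equations have a smooth, geodesically complete, asymptotically flat solution with a stationary axisymmetric metric and angular momentum $J=kQ\ne0$. The same construction gives spinning stars made of a single Dirac field or a single Proca field. It also gives boson stars, both static and non-static, whose only Killing field is time translation. The proof perturbs from the Newtonian limit and does not require the Newtonian solution to be unique or nondegenerate.

## 1. Introduction

### 1.1 The problem

Set Newton's constant, the speed of light and the mass of the field equal to one. Consider the action $\int(R-2L)\sqrt{-g}$, in signature $(-+++)$, where $L$ is one of

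$$
\begin{aligned}
L_{\rm KG}&=\nabla_a\bar\Phi\,\nabla^a\Phi+V(|\Phi|^2),\\
L_{\rm D}&=2\operatorname{Re}\Psi^\dagger(-i\nabla_{e_0}-i\alpha_j\nabla_{e_j}+\beta)\Psi,\\
L_{\rm P}&=\tfrac12(d\bar B)_{ab}(dB)^{ab}+\bar B_aB^a .
\end{aligned}
$$

Here $\Phi$ is a complex scalar, $\Psi$ a Dirac spinor and $B$ a complex one-form. The potential $V(s)=s+O(s^2)$ is real-analytic near $0$, the basic case being $V(s)=s$. The frame $e_a$ is orthonormal, $\beta=\operatorname{diag}(I,-I)$, and $\alpha_j=\begin{pmatrix}0&\sigma_j\\ \sigma_j&0\end{pmatrix}$ with $\sigma_j$ the Pauli matrices. The stress tensor is defined by $\delta(L\sqrt{-g})=-4\pi T^{ab}\delta g_{ab}\sqrt{-g}$ up to a divergence, so that $G_{ab}=8\pi T_{ab}$.

A **star of frequency $\omega$** is a smooth solution on $\mathbb R_t\times\mathbb R^3_X$ with the following properties.

- The metric is independent of $t$ and geodesically complete, and $\partial_t$ is everywhere timelike.
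- The matter field is $e^{-i\omega t}$ times a nonzero, exponentially decaying profile.
- For some $M>0$,
$$g=-\Big(1-\frac{2M}{|X|}\Big)dt^2+\Big(1+\frac{2M}{|X|}\Big)|dX|^2+O_2(|X|^{-3/2}).\tag{1}$$

The symbol $O_2$ includes the corresponding bounds on two derivatives. The Noether charge is
$$Q=-\frac1{8\pi}\,\partial_\omega\!\int L\sqrt{-g}\,d^3X,$$
where the derivative is taken at fixed metric and profile. Let $(r,\theta,X_3)$ be cylindrical coordinates. If $\eta=\partial_\theta$ is a Killing field, the momentum constraint gives the ADM angular momentum as
$$J=\int T^t{}_a\eta^a\sqrt{-g}\,d^3X.$$

### 1.2 Previous results

Rotating boson stars were found numerically in the 1990s by Schunck and Mielke [19] and by Yoshida and Eriguchi [23]. They cannot be obtained by slowly rotating a spherical star [15]. There are also numerical constructions of:

- static dipolar stars (see the survey in [10]) and multipolar stars [13];
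- spinning Proca stars [5] and spinning Dirac stars [14];
- stationary stars with only discrete rotational symmetry [22].

The existence theorems I know of for stars in these models assume spherical symmetry. Bizoń and Wasserman [4] treated the scalar field. Stuart [20] and Rota Nodari [18] treated the Finster–Smoller–Yau system, which uses two Dirac fields of opposite spin so that spherical symmetry is possible.

Rigorous results outside spherical symmetry concern other settings: black holes with scalar hair [7], a negative cosmological constant [8], and fluid, elastic or collisionless matter [12, 2, 3]. For the nonrelativistic equations see [6, 9, 11, 21]. To my knowledge, no star with a non-spherical metric has been proved to exist in any of the three models.

### 1.3 Results

Put $\varepsilon=\sqrt{1-\omega^2}$. A **Newtonian branch** is a family of stars, one for every $\omega$ in an interval $(\omega_0,1)$, with the following properties. The rescaled fields of Section 4 are given by a convergent power series in $\varepsilon^{1/\ell}$ for some integer $\ell\ge1$. The rescaled matter field tends to a solution $u_0\neq0$ of the Choquard equation
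$$(1-\Delta)u=2(N*|u|^2)\,u,\qquad N(x)=\frac1{4\pi|x|}.\tag{2}$$
Finally, $M/\varepsilon$ and $Q/\varepsilon$ both tend to $\|u_0\|_{L^2}^2/4\pi$. We take $\omega_0$ so close to $1$ that $Q>0$.

**Theorem 1 (rotating boson stars).** *For every $k\in\mathbb Z$ and either parity, the Einstein–Klein–Gordon system has a Newtonian branch with*
$$\Phi=f(r,X_3)\,e^{i(k\theta-\omega t)},\qquad J=kQ,$$
*where $f$ is real and has the chosen parity in $X_3$. The metric is axisymmetric and is invariant under $X_3\mapsto-X_3$ and under $(t,\theta)\mapsto(-t,-\theta)$. In the even case $f>0$ on $\{r>0\}$. In the odd case $f>0$ on $\{r>0,\,X_3>0\}$.*

*For $k=0$ the metric is static, and the odd branch consists of dipolar boson stars.*

**Theorem 2 (spinning Dirac and Proca stars).** *Consider a single Dirac field and $j\in\mathbb Z+\frac12$, or a single Proca field and $j\in\mathbb Z$. For either parity under $X\mapsto-X$, there is a Newtonian branch with axisymmetric metric whose matter field $\Xi$ satisfies $\mathrm{Lie}_\eta\Xi=ij\,\Xi$. These stars have $J=jQ$.*

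**Theorem 3 (stars with only one Killing field).** *Let $G\subset O(3)$ be a finite group acting irreducibly on $\mathbb R^3$. Let $\chi:G\to U(1)$ be a character that is nontrivial on some element fixing a line pointwise. Then the Einstein–Klein–Gordon system has a Newtonian branch with $G$-invariant metric and $\Phi(t,\mathsf gX)=\chi(\mathsf g)\Phi(t,X)$, on which every Killing field is a constant multiple of $\partial_t$. The metric is static if $\chi$ is real, and is not static otherwise.*

Static examples come from the tetrahedral, octahedral and icosahedral reflection groups with $\chi=\det$. The rotation group of the tetrahedron has characters of order three, and these give stationary stars that are neither static nor axisymmetric.

The threshold $\omega_0$ is not explicit and depends on the model and the symmetry class. No claim is made about uniqueness or stability.

### 1.4 Method

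The starting point is Stuart's idea [20]: after rescaling, the relativistic system is a regular perturbation of (2). Stuart applies the implicit function theorem, using Lenzmann's theorem that the radial ground state of (2) is nondegenerate. I know of no such theorem for the vortex and multipolar solutions needed here.

Instead we show that, in each symmetry class, the *set* of Newtonian ground states is compact (Section 2). Such a set survives a variational perturbation however degenerate it may be (Section 3). To keep the perturbation variational, we fix the gauge in the Einstein action rather than in the field equations (Section 4). The Bianchi identity then removes the gauge terms (Section 5).

Several ingredients are borrowed. The use of Coulomb attraction to restore compactness comes from [11], and the induction over stabilizers follows [21]. Variational finite-dimensional reduction is classical; see [1]. The Bianchi argument goes back to Choquet-Bruhat and is used for time-independent bodies in [12, 2].

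## 2. Newtonian ground states

Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the norm and the real inner product of $H^1=H^1(\mathbb R^3;\mathbb R^d)$. Put
$$w_u=-N*|u|^2,\qquad D(u)=-\int w_u|u|^2 .$$
The Hardy–Littlewood–Sobolev inequality gives $D(u)\le C\|u\|_{L^{12/5}}^4$. Hardy's inequality gives $|N*(u\cdot v)|\le C\|u\|\|v\|$. Hence $u\mapsto w_u$ is continuous from $H^1$ to $C_0(\mathbb R^3)$, the continuous functions vanishing at infinity.

**Lemma 4.** *On any $H^1$-compact set of solutions of (2), the bounds $|\nabla^iu|\le C_ie^{-3|x|/4}$ hold uniformly, for every $i\ge0$.*

*Proof.* Since $w_u$ is bounded, (2) bounds $u$ in $H^2$. Bootstrapping bounds $u$ in every $H^s$, and bounds all derivatives of $w_u$. By compactness, $2|w_u|\le 7/16$ outside a fixed ball. There Kato's inequality gives $\Delta|u|\ge\frac9{16}|u|$. Comparison with the supersolution $Ce^{-3|x|/4}$ proves the case $i=0$. Interior estimates give the rest. ∎

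Let a compact Lie group $\Gamma$ act orthogonally on $\mathbb R^3$ and on $\mathbb R^d$, not necessarily faithfully. It acts on functions by $(\mathsf g\cdot u)(x)=\mathsf g\,u(\mathsf g^{-1}x)$. Write $H^1_\Gamma$ for the invariant functions and $\operatorname{Fix}\Gamma\subset\mathbb R^3$ for the fixed subspace. Assume $H^1_\Gamma\neq0$, and put
$$m(\Gamma)=\sup\{D(u):u\in H^1_\Gamma,\ \|u\|=1\}.$$
With $m=m(\Gamma)$, the set of ground states is
$$\mathcal M=\{u\in H^1_\Gamma:\ D(u)=m\|u\|^4,\ \ \|u\|^2=1/(2m)\}.$$
Its elements solve (2). Indeed they maximize $D(u)-m\|u\|^4$ on $H^1_\Gamma$, and the gradient of this functional is equivariant.

**Proposition 5.** *Every maximizing sequence for $m(\Gamma)$ has a subsequence that converges in $H^1$ after translations by elements of $\operatorname{Fix}\Gamma$. In particular, if $\operatorname{Fix}\Gamma=\{0\}$, then $\mathcal M$ is nonempty and compact.*

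*Proof.* We use induction on the codimension of $\operatorname{Fix}\Gamma$ and pass to subsequences freely. Let $\|u_n\|=1$ and $D(u_n)\to m$.

Lions' lemma [16] states that a bounded sequence in $H^1$ with $\sup_y\int_{B_1(y)}|u_n|^2\to0$ tends to zero in $L^s$ for $2<s<6$. Since $m>0$, there are points $y_n$ and $\delta>0$ with $\int_{B_1(y_n)}|u_n|^2\ge\delta$.

*Choice of centres.* The same lower bound holds at every point of the orbit $\Gamma y_n$. So this orbit is covered by at most $1/\delta$ balls of radius $2$. The orbit under the identity component $\Gamma_0$ is connected, and therefore has bounded diameter. Replace $y_n$ by its $\Gamma_0$-average, which moves it a bounded distance.

As $\Gamma/\Gamma_0$ is finite, we may assume that for each $\mathsf g\in\Gamma$ the sequence $|\mathsf gy_n-y_n|$ is either bounded or tends to infinity. The elements for which it is bounded form a closed subgroup $\Gamma'$ of finite index $\kappa$. Replace $y_n$ by its $\Gamma'$-average, again a bounded change. Then
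$$y_n\in\operatorname{Fix}\Gamma',\qquad |\mathsf gy_n-y_n|\to\infty\ \ (\mathsf g\notin\Gamma'),\qquad u_n(\cdot+y_n)\rightharpoonup v\in H^1_{\Gamma'}\setminus\{0\}.$$

*Splitting.* Let $\mathsf g_1,\dots,\mathsf g_\kappa$ represent $\Gamma/\Gamma'$. Put $v_n^i=\mathsf g_i\cdot(v(\cdot-y_n))$ and $r_n=u_n-\sum_iv_n^i$. Then $r_n\in H^1_\Gamma$, and $r_n(\cdot+\mathsf g_iy_n)\rightharpoonup0$ for each $i$. Hence $\|r_n\|^2\to1-\mu$, where $\mu=\kappa\|v\|^2\in(0,1]$.

By Rellich's theorem, $|u_n|^2=\sum_i|v_n^i|^2+|r_n|^2+o(1)$ in $L^{6/5}$. The mutual Coulomb energies of these densities tend to zero, because $w_v\in C_0$. Thus $D(u_n)=\kappa D(v)+D(r_n)+o(1)$, and
$$m\le\frac{m(\Gamma')}{\kappa}\,\mu^2+m(1-\mu)^2.\tag{3}$$
If $\kappa=1$, this forces $\mu=1$, which is the required convergence. This covers the base case $\operatorname{Fix}\Gamma=\mathbb R^3$.

*Exclusion of $\kappa>1$.* In this case $\operatorname{Fix}\Gamma'\supsetneq\operatorname{Fix}\Gamma$. By induction, $m(\Gamma')$ is attained at some $v_*$. Cut $v_*$ off radially to obtain $v_R$, supported in $B_R$. By Lemma 4, $\|v_R-v_*\|=O(e^{-cR})$.

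Fix a large $n$, and choose a multiple $y$ of $y_n$ so that the points $\mathsf g_iy$ have mutual distances between $2R$ and $CR$. The function $\tilde u=\sum_i\mathsf g_i\cdot(v_R(\cdot-y))$ lies in $H^1_\Gamma$ and satisfies
$$\|\tilde u\|^2=\kappa+O(e^{-cR}),\qquad D(\tilde u)\ge\kappa\,m(\Gamma')+c'/R-O(e^{-cR}),$$
with $c'>0$. Taking $R$ large gives $m>m(\Gamma')/\kappa$. Now (3) yields $m<m(\mu^2+(1-\mu)^2)\le m$, a contradiction. ∎

## 3. Persistence without nondegeneracy

### 3.1 Function spaces

Let $\langle x\rangle=(1+|x|^2)^{1/2}$. Define weighted Hölder spaces by
$$\|f\|_{C^i_s}=\sup_x\,\langle x\rangle^s\big\|f(x+\tfrac12\langle x\rangle\,\cdot\,)\big\|_{C^{i,1/2}(B_1)},\qquad \|f\|_{E^i}=\|e^{\langle x\rangle/2}f\|_{C^{i,1/2}(\mathbb R^3)}.$$
We use three standard facts. The first two follow from the explicit Green's functions and interior Schauder estimates, and the third from the Arzelà–Ascoli theorem.

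**(F1)** $\Delta:C^2_{3/4}\to C^0_{11/4}$ is an isomorphism. If $f\in C^2_{3/4}$ and $\Delta f\in C^0_{7/2}$, then $f=-(4\pi|x|)^{-1}\int\Delta f+O_2(|x|^{-3/2})$.

**(F2)** $1-\Delta:E^2\to E^0$ is an isomorphism.

**(F3)** Multiplication by an element of $C^2_{3/4}$ is compact from $E^2$ to $E^0$. Multiplication by an element of $E^2$ is compact from $E^2$ to $C^0_{11/4}$.

### 3.2 Admissible Lagrangians

The unknown is $z=(q,p,u)$. The gravitational part $q=(w,a,\gamma)\in C^2_{3/4}$ consists of a function, a one-form and a symmetric two-tensor. The matter part is $\psi=(p,u)\in E^2$. The auxiliary field $p$ is present only in the Proca case.

For a constant $\Lambda\geq0$, put
$$
\begin{aligned}
\mathcal L_0={}&|\nabla w|^2-\tfrac14|\nabla a|^2+\tfrac18|\nabla\gamma|^2-\tfrac1{16}|\nabla\operatorname{tr}\gamma|^2\\
&+|\nabla u|^2+(1+2w)|u|^2-|\nabla p|^2-(1+\Lambda+2w)|p|^2 .
\end{aligned}\tag{4}
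$$
A family of Lagrangians is **admissible** if
$$\mathcal L_\varepsilon=\mathcal L_0+\varepsilon\,\mathcal R_1(\varepsilon,q)[\nabla q]+\varepsilon\,\mathcal R_2(\varepsilon,z,\nabla z)[\psi,\nabla\psi].\tag{5}$$
Here $\mathcal R_1$ and $\mathcal R_2$ are quadratic forms in the bracketed variables, their coefficients are real-analytic on a neighbourhood of $\{\varepsilon=0\}$, and $\mathcal R_1(\varepsilon,0)=0$.

Let $S_\varepsilon(z)=\int\mathcal L_\varepsilon\,dx$. This is finite, since $|\nabla q|^2=O(|x|^{-7/2})$. Integration by parts gives
$$dS_\varepsilon(z)\dot z=2\int\mathcal E(\varepsilon,z)\cdot\dot z,$$
where $\mathcal E$ is the Euler–Lagrange operator. At $\varepsilon=0$ its components are
$$
\begin{gathered}
\mathcal E_w=-\Delta w+|u|^2-|p|^2,\qquad \mathcal E_a=\tfrac14\Delta a,\qquad \mathcal E_\gamma=-\tfrac18\Delta\big(\gamma-\tfrac12(\operatorname{tr}\gamma)I\big),\\
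\mathcal E_p=-(1-\Delta+\Lambda+2w)p,\qquad \mathcal E_u=(1-\Delta+2w)u .
\end{gathered}\tag{6}
$$
The map $\gamma\mapsto\gamma-\frac12(\operatorname{tr}\gamma)I$ is invertible in dimension three.

The remainders in (5) contribute $\varepsilon$ times terms of three kinds.

- $\mathcal R_1$ contributes to $\mathcal E_q$ terms of type $q\nabla^2q$ and $\nabla q\nabla q$. These lie in $C^0_{7/2}$.
- $\mathcal R_2$ contributes to $\mathcal E_q$ terms with at least two factors from $\psi,\nabla\psi,\nabla^2\psi$. These also lie in $C^0_{7/2}$.
- $\mathcal R_2$ contributes to $\mathcal E_\psi$ terms with at least one such factor. These lie in $E^0$.

Composition with an analytic function is an analytic operation in the Banach algebras $C^0_0$ and $C^{0,1/2}(\mathbb R^3)$. Therefore $S_\varepsilon(z)$ and $\mathcal E(\varepsilon,z)\in C^0_{11/4}\times E^0$ are real-analytic in $(\varepsilon,z)$, for $z$ in any given ball and $|\varepsilon|$ small.

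### 3.3 The persistence theorem

Let $\Gamma$ be as in Section 2, with $H^1_\Gamma\neq0$ and $\operatorname{Fix}\Gamma=\{0\}$. Let $\Gamma$ also act orthogonally on the values of each of $a,\gamma,p$, and trivially on the values of $w$.

For $u\in\mathcal M$, let $z_u$ be the configuration with this $u$, with $w=w_u$, and with $a=\gamma=p=0$. By Lemma 4 and Proposition 5, the set $\{z_u:u\in\mathcal M\}$ is compact in $C^2_{3/4}\times E^2$. Fix $\Lambda\ge2\max_{\mathcal M}\|w_u\|_\infty$.

**Theorem 6.** *Suppose that $\mathcal L_\varepsilon$ is admissible and that $\mathcal E(\varepsilon,\cdot)$ is $\Gamma$-equivariant. Then there are $u_0\in\mathcal M$, an integer $\ell\geq1$, and a real-analytic curve $s\mapsto z(s)$ of $\Gamma$-invariant elements of $C^2_{3/4}\times E^2$, such that*
$$z(0)=z_{u_0},\qquad \mathcal E(s^\ell,z(s))=0\quad\text{for all small }s\ge0 .$$
*These solutions are smooth in $x$.*

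*Proof.* All spaces in this proof are restricted to $\Gamma$-invariant elements. Write $y=(q,p)$ and $F=(1-\Delta)^{-1}\mathcal E_u\in E^2$.

**Step 1: the Newtonian Hessian.** For $u\in\mathcal M$, define
$$H_u=I-K_u,\qquad K_uv=(1-\Delta)^{-1}\big(-2w_uv+4(N*(u\cdot v))\,u\big).$$
The operator $K_u$ is compact on $E^2$ by (F1)–(F3). On $H^1_\Gamma$ it is symmetric and compact, and it depends norm-continuously on $u$. Equation (2) gives $H_uu=-2u$.

Since $\mathcal M$ is compact and $E^2$ is dense in $H^1_\Gamma$, there is a finite-dimensional subspace $W\subset E^2$ such that
$$\langle H_uv,v\rangle\ge\tfrac12\|v\|^2\qquad\text{for all }u\in\mathcal M,\ v\perp W.\tag{7}$$
Let $P$ be the $H^1$-orthogonal projection onto $W$. It is bounded on $E^2$. Put $E_\perp=(I-P)E^2$.

**Step 2: a finite-dimensional manifold.** Define
$$\mathcal C(\varepsilon,z)=\big(\mathcal E_y,\ (I-P)F,\ \langle F,u\rangle\big),$$
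whose second component takes values in $E_\perp$. We claim that at each point $(0,z_u)$ with $u\in\mathcal M$, the map
$$(\dot y,v,\tau)\longmapsto D_z\mathcal C(\varepsilon,z)\,(\dot y,\ v+\tau u),\qquad v\in E_\perp,\ \tau\in\mathbb R,\tag{8}$$
is an isomorphism.

By (6), the block $D_y\mathcal E_y$ is diagonal there. Its $q$-part is invertible by (F1). Its $p$-part is Fredholm of index zero by (F2) and (F3), and is injective because $\Lambda+2w_u\ge0$. So $D_y\mathcal E_y$ is invertible.

Given $\dot u$, the linearization of $\mathcal E_y=0$ has the solution $\dot w=-2N*(u\cdot\dot u)$, $\dot a=\dot\gamma=\dot p=0$. The Schur complement in (8) is therefore
$$(v,\tau)\longmapsto\big((I-P)H_u(v+\tau u),\ \langle H_u(v+\tau u),u\rangle\big).$$
This is a compact perturbation of the identity on $E_\perp\times\mathbb R$. If $(v,\tau)$ is in its kernel, then $H_u(v+\tau u)$ is orthogonal to both $v$ and $u$. Hence
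$$0=\langle H_u(v+\tau u),v-\tau u\rangle=\langle H_uv,v\rangle+2\tau^2\|u\|^2 .$$
By (7), $v=0$ and $\tau=0$. This proves the claim.

Put $\mathbf M=\{(0,z_u):u\in\mathcal M\}$. Choose an open neighbourhood $\mathcal O$ of $\mathbf M$ on which (8) is an isomorphism, $u\not\equiv0$, and $1+\Lambda+2w\ge\frac12$. By the analytic implicit function theorem,
$$Z=\{(\varepsilon,z)\in\mathcal O:\mathcal C(\varepsilon,z)=0\}$$
is a finite-dimensional real-analytic manifold, and $\varepsilon:Z\to\mathbb R$ is a submersion. Denote its fibres by $Z_\varepsilon$.

**Step 3: critical points on $Z_\varepsilon$ are solutions.** At $z\in Z_\varepsilon$, the directions $(\dot y,v+\tau u)$ form a complement to $T_zZ_\varepsilon=\ker D_z\mathcal C$, because (8) is an isomorphism. In these directions
$$dS_\varepsilon(z)(\dot y,v+\tau u)=2\int\mathcal E_y\cdot\dot y+2\langle F,v+\tau u\rangle=0,$$
because $\mathcal C=0$. So at a critical point of $S_\varepsilon|_{Z_\varepsilon}$, the differential $dS_\varepsilon$ vanishes in all invariant directions. Since $\mathcal E(\varepsilon,z)$ is itself invariant, averaging test functions over $\Gamma$ gives $\mathcal E(\varepsilon,z)=0$.

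**Step 4: minimization.** On $Z_0$, equations (6) give $a=\gamma=p=0$ and $w=w_u$. The last constraint then reads $\|u\|^2=2D(u)$. Since $D(u)\le m\|u\|^4$, we obtain
$$S_0=\|u\|^2-D(u)=\tfrac12\|u\|^2\ge\frac1{4m}\quad\text{on }Z_0,$$
with equality exactly on $\mathbf M$.

Let $\mathcal N$ be a compact neighbourhood of $\mathbf M$ in $Z$. The submersion $\varepsilon$ has a local section through any point of $\mathbf M$. Hence, for small $\varepsilon$, the compact set $\mathcal N\cap Z_\varepsilon$ is nonempty, and the minimum of $S_\varepsilon$ on it is at most $1/(4m)+o(1)$.

As $\varepsilon\to0$, the minimizers can therefore accumulate only on $\mathbf M$. So for small $\varepsilon$ they lie in the interior of $\mathcal N$. By Step 3 they solve $\mathcal E=0$.

**Step 5: an analytic branch.** The solutions in $Z$ with $\varepsilon>0$ form the semianalytic set
$$\Sigma=\{\varepsilon>0,\ PF=0\}\subset Z.$$
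By Step 4, its closure contains a point $(0,z_{u_0})\in\mathbf M$.

The curve selection lemma [17] states that any point in the closure of a semianalytic set is the value at $s=0$ of a real-analytic curve lying in the set for small $s>0$. Along such a curve $\varepsilon(s)=s^\ell c(s)$, with $c$ analytic and $c(0)>0$. Take $s\,c(s)^{1/\ell}$ as the new parameter.

Finally, $\mathcal E=0$ is a quasilinear system. After multiplication by a constant invertible matrix, its principal part is $\Delta+O(\varepsilon)\nabla^2$. Schauder theory makes its $C^{2,1/2}$ solutions smooth. ∎

## 4. The Einstein–matter Lagrangians are admissible

In this section $\equiv$ means equality up to a spatial divergence. Such terms do not affect the Euler–Lagrange operator.

### 4.1 Gravity

A $t$-independent metric with $\partial_t$ timelike can be written uniquely as
$$g=-e^{2U}(dt+A)^2+e^{-2U}h,$$
where $U$ is a function, $A$ a one-form and $h$ a Riemannian metric on $\mathbb R^3$. The standard Kaluza–Klein reduction gives
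$$-\tfrac12(R-2L)\sqrt{-g}\equiv\sqrt h\,\Big(-\tfrac12R_h+|dU|_h^2-\tfrac18e^{4U}(dA)_{ij}(dA)^{ij}+e^{-2U}L\Big).\tag{9}$$

For matter of fixed frequency $\omega$, the Euler–Lagrange equations of (9) are the full field equations. Indeed, $(U,A,h)$ parametrize all ten metric components. The divergence in the four-dimensional first variation formula is that of a $t$-independent vector density, and so it is purely spatial.

We rescale by
$$\omega=\sqrt{1-\varepsilon^2},\quad x=\varepsilon X,\quad U=\varepsilon^2w(x),\quad A_i=\varepsilon^2a_i(x),\quad h_{ij}=\delta_{ij}+\varepsilon^2\gamma_{ij}(x).$$
Components refer to the coordinates $X$, and derivatives of rescaled fields are taken in $x$. Put $b(\gamma)_j=\partial_i\gamma_{ij}-\frac12\partial_j\operatorname{tr}\gamma$.

Our Lagrangian is $\varepsilon^{-6}$ times (9), plus the gauge-fixing term
$$\tfrac14|b(\gamma)|^2-\tfrac14(\operatorname{div}a)^2.\tag{10}$$

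Up to a divergence, $\sqrt hR_h$ is a quadratic form in the first derivatives of $h$, with coefficients analytic in $h$. So $\varepsilon^{-6}$ times the gravitational part of (9) is a quadratic form in $\nabla q$, with coefficients analytic in $\varepsilon^2q$. At $\varepsilon=0$ it is equivalent to
$$|\nabla w|^2-\tfrac14|\nabla a|^2+\tfrac14(\operatorname{div}a)^2+\tfrac18|\nabla\gamma|^2-\tfrac1{16}|\nabla\operatorname{tr}\gamma|^2-\tfrac14|b(\gamma)|^2 .$$
The $\gamma$-terms are the Fierz–Pauli Lagrangian. They can be checked from the linearized Ricci tensor $-\frac12\Delta\gamma_{ij}+\partial_{(i}b(\gamma)_{j)}$. Adding (10) gives the first line of (4), with a remainder of type $\varepsilon\mathcal R_1$.

Since $e^{-2U}\sqrt h=1+O(\varepsilon^2)$, it remains to expand $\varepsilon^{-6}L$. We use the frame
$$e_0=e^{-U}\partial_t,\qquad e_j=e^U(h^{-1/2})_{ji}(\partial_{X^i}-A_i\partial_t).$$
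On the profile of a field of frequency $\omega$, these vectors act as
$$e_0=-i\omega e^{-\varepsilon^2w},\qquad e_j=\varepsilon\,(\delta_{ji}+O(\varepsilon^2))(\partial_i+i\omega\varepsilon a_i).\tag{11}$$
The connection coefficients of the frame are $\varepsilon^3$ times analytic functions of $(\varepsilon,q,\nabla q)$. In the Lagrangians below, $O(\varepsilon)$ denotes $\varepsilon$ times a quadratic form in the matter fields and their first derivatives, with analytic coefficients as in (5).

### 4.2 The scalar field

Put $\Phi=\varepsilon^2e^{-i\omega t}u(x)$, with $u\in\mathbb C$. Then
$$\varepsilon^{-6}e^{-2U}L_{\rm KG}=|\nabla u+i\omega\varepsilon au|_h^2+\varepsilon^{-6}\big(e^{-2U}V(\varepsilon^4|u|^2)-\omega^2e^{-4U}\varepsilon^4|u|^2\big).\tag{12}$$
We have $e^{-2U}-\omega^2e^{-4U}=\varepsilon^2(1+2w)+O(\varepsilon^4)$. So (12) equals $|\nabla u|^2+(1+2w)|u|^2+O(\varepsilon)$, and the total Lagrangian is admissible.

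### 4.3 The Dirac field

Put $\Psi=\varepsilon^2e^{-i\omega t}(u,\frac\varepsilon2v)$, with $u,v\in\mathbb C^2$. The spin connection contributes to $L_{\rm D}$ only at order $\varepsilon^7$. The remaining terms are
$$2\varepsilon^4(1-\omega e^{-U})|u|^2-\tfrac12\varepsilon^6(1+\omega e^{-U})|v|^2+\varepsilon^5\operatorname{Re}\big(u^\dagger(-i\sigma_je_j)v+v^\dagger(-i\sigma_je_j)u\big).$$
Use (11), and integrate by parts to remove all derivatives from $v$. This gives
$$\varepsilon^{-6}L_{\rm D}\sqrt{-g}\equiv(1+2w)|u|^2-|v|^2+2\operatorname{Re}v^\dagger(-i\sigma\cdot\nabla u)+O(\varepsilon).$$
The remainder is quadratic in $(u,\nabla u,v)$, with coefficients depending on $(\varepsilon,q,\nabla q)$.

The equation for $v$ is now linear and algebraic. For small $\varepsilon$ it has the unique solution $v=-i\sigma\cdot\nabla u+O(\varepsilon)$, which is linear in $(u,\nabla u)$ with analytic coefficients. Substitute this into the Lagrangian. Because the Lagrangian is stationary in $v$, the substitution does not change the other Euler–Lagrange equations.

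Since $|\sigma\cdot\nabla u|^2\equiv|\nabla u|^2$, the result is $|\nabla u|^2+(1+2w)|u|^2+O(\varepsilon)$. The total Lagrangian is again admissible.

### 4.4 The Proca field

Put $B(e_0)=\varepsilon^2e^{-i\omega t}p$ and $B(e_j)=\varepsilon^2e^{-i\omega t}u_j$, so that $\psi=(p,u)\in\mathbb C\times\mathbb C^3$. We temporarily add a covariant term of Stueckelberg type:
$$\tilde L_{\rm P}=L_{\rm P}+\lambda|\nabla^aB_a|^2,\qquad\lambda=(1+\Lambda\varepsilon^2)^{-1}.$$
Commuting covariant derivatives gives
$$\tilde L_{\rm P}\sqrt{-g}\equiv\big(\nabla_a\bar B_c\nabla^aB^c+\bar B_aB^a+(\lambda-1)|\nabla^aB_a|^2+R^{ac}\bar B_aB_c\big)\sqrt{-g}.$$
By (11), omitting the factor $e^{-i\omega t}$, the frame components satisfy
$$\nabla_0B_c=\varepsilon^2\big(-i\omega e^{-U}\psi_c+O(\varepsilon^3)\big),\qquad\nabla_jB_c=\varepsilon^3\big(\partial_j\psi_c+O(\varepsilon)\big).$$
Here the errors are linear in $(\psi,\nabla\psi)$. After division by $\varepsilon^6$, the terms contribute as follows.

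- Since $1-\omega^2e^{-2U}=\varepsilon^2(1+2w)+O(\varepsilon^4)$, the first two terms give $|\nabla u|^2-|\nabla p|^2+(1+2w)(|u|^2-|p|^2)+O(\varepsilon)$.
- The third term gives $-\Lambda|p|^2+O(\varepsilon)$.
- The Ricci term carries a factor $\varepsilon^2$. It is affine in $\nabla^2q$, and the coefficients of $\nabla^2q$ contain no derivatives. One integration by parts puts it in the form $\varepsilon\mathcal R_2$.

The total Lagrangian is therefore admissible.

### 4.5 Symmetries

The frame and the term (10) are compatible with $O(3)$. So in all three models $\mathcal E$ is equivariant under rotations (lifted to $SU(2)$ for spinors), under spatial inversion, and under constant phase changes. For spinors, inversion acts by $\Psi(X)\mapsto\beta\Psi(-X)$.

In the scalar case $\mathcal E$ is also equivariant under time reversal,
$$\mathsf T:(w,a,\gamma,u)\mapsto(w,-a,\gamma,\bar u).$$

## 5. Recovering the Einstein equations

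**Theorem 7.** *In any of the three models, let $\Gamma$ be a compact group of the symmetries in Section 4.5, with $\operatorname{Fix}\Gamma=\{0\}$ and $H^1_\Gamma\ne0$. Then there is a Newtonian branch of $\Gamma$-invariant stars with $u_0\in\mathcal M$. Along it, $\operatorname{div}a=0$ and $b(\gamma)=0$.*

*Proof.* Theorem 6 gives smooth solutions of the gauge-fixed equations for all small $\varepsilon>0$. They converge to $z_{u_0}$ in $C^2_{3/4}\times E^2$.

**The gauge conditions.** The term (10) contains no matter fields, so the matter equations hold. In the Proca case these are, for now, the equations of $\tilde L_{\rm P}$. By covariance of the matter action, $\nabla_aT^{ab}=0$. By the Bianchi identity, $G^{ab}-8\pi T^{ab}$ is divergence-free. Hence
$$\int(G^{ab}-8\pi T^{ab})(\mathrm{Lie}_\xi g)_{ab}\sqrt{-g}\,d^3X=0$$
for every $t$-independent vector field $\xi$ with compact spatial support.

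Thus the variation of the integral of (9) in the direction $\mathrm{Lie}_\xi g$ vanishes. The total variation vanishes too, so
$$\int b(\gamma)\cdot b(\dot\gamma)-\operatorname{div}a\,\operatorname{div}\dot a=0\tag{13}$$
for the corresponding variations $\dot a,\dot\gamma$.

First take $\xi=\varphi(x)\partial_t$. Then $\dot\gamma=0$, and $\dot a$ is a nonzero constant multiple of $\nabla\varphi$. By (13), $\operatorname{div}a$ is harmonic. It tends to zero at infinity, so it vanishes.

Next take $\xi=\xi^i(x)\partial_{x^i}$. Then $\varepsilon^2\dot\gamma=\mathrm{Lie}_\xi(\delta+\varepsilon^2\gamma)$, and (13) becomes
$$\int b(\gamma)\cdot\mathcal P\xi=0,\qquad \mathcal P\xi=\Delta\xi+\varepsilon^2\,b(\mathrm{Lie}_\xi\gamma).\tag{14}$$
This identity extends to all $\xi\in C^2_{3/4}$. To see this, mollify and cut off at radius $R$. The integrand is then $O(\langle x\rangle^{-7/4-11/4})$ uniformly in $R$, so dominated convergence applies.

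The operator $\mathcal P:C^2_{3/4}\to C^0_{11/4}$ differs from $\Delta$ by $O(\varepsilon^2)$ in norm. By (F1) it is onto for small $\varepsilon$. So (14) gives $b(\gamma)=0$.

The term (10) is quadratic in quantities that vanish, so its first variation is zero in every direction. Therefore $G_{ab}=8\pi T_{ab}$.

**The Lorenz condition.** In the Proca case, write $\nabla^aB_a=e^{-i\omega t}\varsigma(x)$. The divergence of the matter equation is
$$(\Box_g-1-\Lambda\varepsilon^2)(e^{-i\omega t}\varsigma)=0.$$
The function $\varsigma$ is smooth and decays exponentially together with its gradient. Multiply by $e^{i\omega t}\bar\varsigma$ and integrate. The computation in (12) gives
$$\int\Big(|\nabla\varsigma+i\omega\varepsilon a\varsigma|_h^2+\big(1+\Lambda+2w+O(\varepsilon^2)\big)|\varsigma|^2\Big)\sqrt h\,dx=0 .$$
Since $1+\Lambda+2w\ge\frac12$, we get $\varsigma=0$. The added term $\lambda|\nabla^aB_a|^2$ therefore has zero first variation, and the Einstein–Proca equations hold.

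**Asymptotics.** By (6) and the list that follows it, $\Delta q\in C^0_{7/2}$ and
$$\int\Delta w=\int(|u|^2-|p|^2)+O(\varepsilon).$$
By (F1), $q=(c_w,c_a,c_\gamma)/|x|+O_2(|x|^{-3/2})$ with constant coefficients.

The condition $\operatorname{div}a=0$ forces $c_a=0$. The condition $b(\gamma)=0$ forces $c_\gamma-\frac12(\operatorname{tr}c_\gamma)I=0$, and hence $c_\gamma=0$. This proves (1), with
$$M=\frac\varepsilon{4\pi}\int\Delta w=\frac{\varepsilon}{4\pi}\big(\|u_0\|^2_{L^2}+o(1)\big).$$
In each model, (11) gives $-\partial_\omega L=2\varepsilon^4|u|^2+O(\varepsilon^5e^{-|x|})$ for the original Lagrangian $L$. Hence $Q$ has the same leading term as $M$.

**Completeness.** Along a geodesic $c$, both $g(\dot c,\dot c)$ and $g(\dot c,\partial_t)$ are constant. So
$$g(\dot c,\dot c)+2e^{-2U}g(\dot c,\partial_t)^2=e^{2U}(\dot t+A(\dot X))^2+e^{-2U}h(\dot X,\dot X)$$
is bounded. The right side is uniformly equivalent to the Euclidean $|\dot c|^2$. Hence $c$ extends to all values of its parameter. ∎

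## 6. Proofs of Theorems 1–3

### 6.1 Angular momentum

The following identity is familiar from the physics literature [19, 14].

**Lemma 8.** *If a star has $\mathrm{Lie}_\eta g=0$ and $\mathrm{Lie}_\eta\Xi=ij\,\Xi$, then $J=jQ$.*

*Proof.* Pull the solution back by the diffeomorphism $\theta\mapsto\theta+st$. The new metric is independent of $t$, and the new matter field has frequency $\omega-js$. For spinors we use a $t$-independent frame. The diffeomorphism has Jacobian one and fixes $\{t=0\}$ pointwise, so $\int_{t=0}L\sqrt{-g}\,d^3X$ does not depend on $s$.

Differentiate at $s=0$. The metric variation is $dt\otimes\eta^\flat+\eta^\flat\otimes dt$, which contributes $-8\pi J$. The change of frequency contributes $8\pi jQ$. The change of profile contributes nothing, by the matter equation and exponential decay. ∎

### 6.2 Proof of Theorem 1

Let $\Gamma$ be generated by:

- the rotations about the $x_3$-axis through angles $\vartheta$, combined with the phases $e^{ik\vartheta}$;
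- the reflection $x_3\mapsto-x_3$, combined with the chosen sign;
- the reflection $x_2\mapsto-x_2$, combined with $\mathsf T$;
- $\mathsf T$ itself, if $k=0$.

Then $\operatorname{Fix}\Gamma=\{0\}$. The space $H^1_\Gamma\neq0$ consists of the functions $fe^{ik\theta}\in H^1$ with $f=f(r,x_3)$ real and of the chosen parity. For $k=0$, invariance under $\mathsf T$ gives $a=0$. Theorem 7 and Lemma 8 now give every assertion except the positivity of $f$.

Let $\Omega$ be the domain $\{r>0\}$ in the even case, and $\{r>0,x_3>0\}$ in the odd case. Write $u_0=f_0e^{ik\theta}$. Replacing $f_0$ by $|f_0|$ on $\Omega$, and extending with the same parity, gives another element of $\mathcal M$. It solves (2), so the strong maximum principle shows that $f_0$ has no zero in $\Omega$. Changing the sign of the branch if necessary, we may assume $f_0>0$ there.

For $v\in H^1_\Gamma$, the Cauchy–Schwarz inequality for the Coulomb energy gives
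$$\mathcal B_0(v):=\|v\|^2+2\int w_{u_0}|v|^2\ \ge\ \|v\|^2-2\sqrt{D(u_0)D(v)}\ \ge\ (1-2m\|u_0\|^2)\|v\|^2=0 .$$
Equality forces $|v|=c|u_0|$. Then $v/u_0\in H^1_{\rm loc}(\Omega)$ takes only the values $\pm c$, so $v\in\mathbb Ru_0$. Since $\mathcal B_0$ is a compact perturbation of $\|\cdot\|^2$, it is coercive on $u_0^\perp$.

By (12), the Klein–Gordon equation says that $u=fe^{ik\theta}$ lies in the kernel of the form
$$\mathcal B_\varepsilon(v)=\int\Big(|\nabla v+i\omega\varepsilon av|_h^2+\varepsilon^{-2}\big(e^{-2U}V'(\varepsilon^4|u|^2)-\omega^2e^{-4U}\big)|v|^2\Big)\sqrt h\,dx .$$
As $\varepsilon\to0$, this form converges in norm to $\mathcal B_0$. So it is positive definite on $u_0^\perp$ for small $\varepsilon$.

Suppose $f$ changed sign in $\Omega$. Its positive and negative parts would give a splitting $u=u_++u_-$ into nonzero elements of $H^1_\Gamma$ that are $\mathcal B_\varepsilon$-orthogonal. Testing the equation with $u_\pm$ shows that $\mathcal B_\varepsilon$ vanishes on their two-dimensional span. That span meets $u_0^\perp$ nontrivially, a contradiction.

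Since $f\to f_0$, it follows that $f\ge0$ in $\Omega$. The function $f$ solves a real linear elliptic equation there, so the strong maximum principle gives $f>0$. ∎

### 6.3 Proof of Theorem 2

Let $\Gamma$ be generated by the rotations about the $x_3$-axis through angles $\vartheta\in\mathbb R/4\pi\mathbb Z$, combined with the phases $e^{ij\vartheta}$, and by inversion combined with the chosen sign. Then $\operatorname{Fix}\Gamma=\{0\}$, and invariant fields satisfy $\mathrm{Lie}_\eta\Xi=ij\,\Xi$.

Let $\mathbf e$ be a constant spinor or vector with spin $j_0$ about the axis, where $j_0=\frac12$ or $1$ respectively. For a suitable sign and a suitable $\nu\in\{0,1\}$, the function
$$(x_1\pm ix_2)^{|j-j_0|}\,x_3^\nu\,e^{-|x|^2}\,\mathbf e$$
lies in $H^1_\Gamma$. Apply Theorem 7 and Lemma 8. ∎

### 6.4 Proof of Theorem 3

Let $\Gamma$ be $G$, acting on the values of $u$ through $\chi$. If $\chi$ is real, adjoin $\mathsf T$; this forces $a=0$, so the metric is static. Irreducibility gives $\operatorname{Fix}\Gamma=\{0\}$. Averaging a small real bump function centred at a point with trivial stabilizer in $G$ shows that $H^1_\Gamma\ne0$. So Theorem 7 gives a branch.

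**Killing fields.** Suppose that for a sequence $\varepsilon_n\to0$ there are Killing fields $\xi_n\notin\mathbb R\partial_t$. In the coordinates $(\tau,x)=\varepsilon(t,X)$, the metrics $\varepsilon^2g$ converge in $C^2$ to the Minkowski metric. Subtract a multiple of $\partial_\tau$ and normalize, so that
$$\xi_n^\tau(0)=0,\qquad|\xi_n(0)|+|\partial\xi_n(0)|=1.$$
The second covariant derivative of a Killing field is a contraction of the curvature with the field. Integrating this identity along rays bounds $\xi_n$ in $C^2_{\rm loc}$. A subsequence therefore converges in $C^1_{\rm loc}$ to a nonzero Minkowski Killing field
$$\xi=(\mathbf b\cdot x)\,\partial_\tau+(\tau\mathbf b+\mathbf c+\mathbf n\times x)\cdot\nabla .$$

Each $\xi_n$ annihilates the scalar curvature. The trace of the Einstein equations gives $R=2\nabla_a\bar\Phi\nabla^a\Phi+4V$. So $R/(2\varepsilon^4)$ converges in $C^1$ to $\rho=|u_0|^2$. Hence
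$$(\tau\mathbf b+\mathbf c+\mathbf n\times x)\cdot\nabla\rho=0\quad\text{for all }\tau .$$
Multiply by $x$ and integrate. Since $\int x\rho=0$ by $G$-invariance, we obtain $\mathbf b=\mathbf c=0$. Thus $\mathbf n\ne0$.

The vectors $\mathbf n$ with $(\mathbf n\times x)\cdot\nabla\rho=0$ form a $G$-invariant subspace, which must then be all of $\mathbb R^3$. So $\rho$ is radial. But the hypothesis on $\chi$ makes $u_0$ vanish on a line through the origin. Therefore $\rho=0$, a contradiction. So for small $\varepsilon$ every Killing field is a constant multiple of $\partial_t$.

**Non-staticity.** Let $\chi$ be non-real, and suppose the metric is static along a sequence $\varepsilon_n\to0$. By the previous step, $\partial_t$ must be hypersurface-orthogonal, that is, $da=0$. Since also $\operatorname{div}a=0$ and $a$ decays, $a=0$.

By (12), the equation for $a$ then reduces to $\operatorname{Im}(\bar u\nabla u)=0$. In the limit, $\operatorname{Im}(\bar u_0\nabla u_0)=0$. So $u_0$ has a constant phase $e^{i\vartheta}$ on some ball.

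The function $\operatorname{Im}(e^{-i\vartheta}u_0)$ vanishes on that ball and is annihilated by $1-\Delta+2w_{u_0}$. By unique continuation for Schrödinger operators with bounded potential, it vanishes everywhere. But a nonzero real function cannot transform by a non-real character. This contradiction completes the proof. ∎
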